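\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\Zhat}{\widehat{\Z}}
\newcommand{\perf}{\textup{perf}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\newcommand{\defi}[1]{\textsf{#1}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Fields with the absolute Galois group of a global function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A global function field $K$ is determined among global fields by its absolute Galois group. We find all fields, of any characteristic and transcendence degree, that have the same absolute Galois group as $K$. They are $K$, its perfect closure, and the henselian fields with trivial inertia whose residue field is that perfect closure.
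\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a global function field of characteristic $p$, with algebraic closure $\overline K$ and perfect closure $K^\perf$. For a field $F$ with separable closure $F^s$, write $G_F=\Gal(F^s/F)$. Suppose $F$ has a henselian valuation $w$ whose inertia group in $G_F$ is trivial. Then $G_F$ is the absolute Galois group of the residue field $Fw$. This produces many fields with $G_F\simeq G_K$, such as the Hahn series field $K^\perf((X^\Q))$ and its analogues in characteristic $0$. Our main theorem says that there are no others.

\begin{Theorem}\label{thm:main}
Let $F$ be any field and let $\theta\colon G_F\to G_K$ be an isomorphism of profinite groups. Then $F$ has a henselian valuation $w$, possibly trivial, with trivial inertia group and with $(Fw)^\perf\simeq K^\perf$. Moreover, $\theta$ is induced by an isomorphism from the perfect closure of the residue field of $F^s$ onto $\overline K$.
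\end{Theorem}

\begin{Corollary}\label{cor:main}
A field $F$ satisfies $G_F\simeq G_K$ if and only if one of the following holds.
\begin{enumerate}
\item $F\simeq K$ or $F\simeq K^\perf$.
\item $F$ has a nontrivial henselian valuation with trivial inertia group, divisible value group and residue field isomorphic to $K^\perf$.
\end{enumerate}
\end{Corollary}

Hilbertian fields have no nontrivial henselian valuation, so $G_K$ determines $K^\perf$ among the perfect closures of all Hilbertian fields. It also follows that $G_K$ is not isomorphic to a closed subgroup of $G_\Q$.

The problem of describing all fields with a given absolute Galois group goes back to Artin and Schreier, who solved it for $\mathbb R$. For $p$-adic fields it was solved by Neukirch, Pop, Efrat and Koenigsmann (see \cite{Efrat,GKS}). Local fields of characteristic $p$ were studied by Efrat and Fesenko \cite{EF} and by Dittmann \cite{Dittmann}. For $K$ as above, Theorem~\ref{thm:main} is due to Uchida \cite{Uchida} when $F$ is a global function field and to Pop when $F$ is finitely generated (see \cite{Efrat}). For arbitrary $F$ it is the function field case of the description proposed by Koenigsmann for fields with the Galois group of $\Q$ (see \cite{Koenigsmann}).

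An element of $F$ gives a homomorphism from $G_K$ to the tame Galois group of $\F_q(t)$, and we must show that this comes from a rational function. Sa\"idi and Tamagawa \cite{ST} proved results of this kind for open homomorphisms satisfying conditions on decomposition and inertia groups. Those conditions are not available here, because the valuations supplied by \cite{EF} may have large residue fields and value groups. Theorem~\ref{thm:hom} below does without them. The starting point of its proof is that each tame Dirichlet $L$-function of $\F_q(t)$ divides an $L$-function of $K$. By averaging over characters whose zeros cluster, we turn this into a linear equation in profinite $S$-units that holds at a positive proportion of places of a given degree. We then solve the equation by a variant of Stepanov's method.

\section{The Valuations on $F$}

Write $K=\F_q(B)$ with $B$ smooth, projective and geometrically irreducible. Let $k$ be the algebraic closure of $\F_q$ in $K^s$, and put $G=G_K$ and $G^0=G_{kK}$. A place $v$ of $K^s$ lies above a point $b\in B(k)$. Its decomposition, inertia and wild inertia groups are $D_v\supset I_v\supset P_v$. Let $\Zhat'=\prod_{\ell\ne p}\Z_\ell$. For $\alpha\in\Zhat$ the unit $p^\alpha\in\Zhat'$ is defined by continuity, and $a\mapsto a^{p^\alpha}$ is an automorphism of $k$. Put
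\[
\widehat K=\varprojlim_{p\nmid n}K^\times/K^{\times n}=\HH^1(G,\Zhat'(1))\supset K^\times .
\]
An element $x\in\widehat K$ has an order $\ord_bx\in\Zhat'$ at each $b\in B(k)$, and a value $x(b)\in k^\times$ where this order is $0$. Since class groups are finite, an element whose order vanishes outside a finite nonempty set $S$ of closed points lies in $\mathcal O_S^\times\otimes\Zhat'$. If all orders vanish, it lies in $\F_q^\times$.

Let $\Omega$ be the maximal extension of $k(t)$ that is tamely ramified everywhere. Consider a continuous homomorphism
\[
\varphi\colon G\to\Gal(\Omega/\F_q(t))
\]
commuting with the projections to $\Gal(k/\F_q)$. A place of $\Omega$ fixed by $\varphi(D_v)$ is a \defi{centre} of $v$. We call $\varphi$ \defi{admissible} if $\varphi(I_v)$ is a pro-$p$ group whenever $v$ has no centre.

Say that $\varphi$ \defi{lifts} to a cover $Y\to\PP^1$ with $\F_q(Y)\subset\Omega$ if its image fixes $\F_q(Y)$. Kummer theory then gives $\varphi^*\colon\F_q(Y)^\times\to\widehat K$, which is the identity on constants. Restricting to $D_v$ and $I_v$ shows that
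\begin{equation}\label{eq:eval}
\begin{aligned}
&\ord_b\varphi^*h=0&&\text{if $v$ has no centre,}\\
&\ord_b\varphi^*h=0\ \text{ and }\ (\varphi^*h)(b)=h(P)&&\text{if $v$ has a centre above $P\in Y(k)$ and $h(P)\in k^\times$.}
\end{aligned}
\end{equation}
Applied to open subgroups of $G$, this shows that a centre is unique. The point $P$ depends only on $b$, and we call it the centre of $b$ on $Y$. The following theorem is proved in Sections \ref{sec:centres}--\ref{sec:units}.

\begin{Theorem}\label{thm:hom}
Suppose $\varphi$ is admissible and at least two points of $\PP^1(k)$ are centres. Then there are a nonconstant $g\in K$ and an $\alpha\in\Zhat$ with $\varphi^*t=g^{p^\alpha}$ and $\varphi^*(1-t)=(1-g)^{p^\alpha}$.
\end{Theorem}

Now let $F$ be as in Theorem~\ref{thm:main} and identify $G_F$ with $G$ through $\theta$. Let $\mu\subset F^s$ be the group of roots of unity of order prime to $p$.

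\begin{Proposition}\label{prop:local}
There is a $G$-equivariant family of valuations $w_v$ on $F^s$, indexed by the places of $K^s$, with the following properties. These also hold for every finite separable extension of $F$ and the corresponding extension of $K$.
\begin{enumerate}
\item All $w_v$ have residue characteristic $p$ and agree on the algebraic closure of the prime field. The residue field of this common restriction can be identified $G$-equivariantly with $k$. Thus $\mu\simeq k^\times$, and there is a Kummer map $\delta\colon F^\times\to\widehat K$.
\item Distinct places of $K$ give incomparable valuations on $F$.
\item For $f\in F\setminus(\mu\cup\{0\})$ there is an admissible $\varphi_f$ with $\varphi_f^*t=\delta(f)$ and $\varphi_f^*(1-t)=\delta(1-f)$. If the residue of $f$ at $w_v$ lies in $\PP^1(k)$, then it is the centre of $v$ on $\PP^1$.
\end{enumerate}
\end{Proposition}

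\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $f\in F^s$ let $\bar f(v)$ be its residue at $w_v$, possibly $\infty$. When discussing finitely many elements we work over a finite extension of $F$ containing them.

Suppose first that $\bar f$ takes two distinct values in $\PP^1(k)$. Theorem~\ref{thm:hom} gives $\delta(f)=g^{p^\alpha}$ and $\delta(1-f)=(1-g)^{p^\alpha}$. We claim that
\begin{equation}\label{eq:res}
\bar f(v)=g(v)^{p^\alpha}\qquad\text{for all }v.
\end{equation}
A unit of $w_v$ has Kummer class of order $0$ at $v$, by Lemma~\ref{lem:inertia} below. So if $g(v)\in\{0,\infty\}$, then $\bar f(v)\in\{0,\infty\}$. Otherwise let $\zeta\in\mu$ lift $g(v)^{p^\alpha}$, so that $\delta(f/\zeta)$ has value $1$ at $v$. By Theorem~\ref{thm:hom} for $f/\zeta$, the order of $\delta(1-f/\zeta)$ at $v$ is nonzero, and $1-f/\zeta$ is not a unit. In both cases $\bar f(v)\in\PP^1(k)$. Now \eqref{eq:res} follows from \eqref{eq:eval}, applied to one of $t$, $1-t$, $t/(t-1)$ that is a unit at $\bar f(v)$.

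Next let $f$ and $v$ be arbitrary, with $\bar f(v)\ne\infty$. By approximation for incomparable valuations \cite[Theorem 3.2.7]{EP}, some element has residue $\bar f(v)$ at $v$ and residues $0$ and $1$ at two other places. Hence $\bar f(v)\in k$. So every $\bar f$ is either constant or of the form \eqref{eq:res}, and the second case occurs.

The class of $\alpha$ in $\Zhat/\Z$ does not depend on $f$. To see this, let $f'$ give $(g',\alpha')$ with $\alpha'-\alpha\notin\Z$. The residue of $ff'$ is either a constant in $k^\times$ or nonconstant. Thus for some $\alpha''$ all orders of $\delta(ff')=g^{p^\alpha}g'^{p^{\alpha'}}$ lie in $\Z p^{\alpha''}$. Taking orders at a zero of $g$ and at a zero of $g'$, Lemma~\ref{lem:indep} gives $\alpha\equiv\alpha''\equiv\alpha'\bmod\Z$, a contradiction.

Fix a representative $\alpha$. For each $f\in F^s$ there is then a unique $\rho(f)\in\overline K\cup\{\infty\}$ with $\bar f(v)=\rho(f)(v)^{p^\alpha}$ for all $v$. The map $\rho$ is $G$-equivariant. The set $\mathcal O=\{f:\rho(f)\ne\infty\}$ is a ring and $\rho$ is a homomorphism on it, as one checks at the places where the residues involved are finite. Since $\rho(1/f)=1/\rho(f)$, it is a valuation ring of $F^s$ with maximal ideal $\ker\rho$. It is stable under $G$, so its restriction $w$ to $F$ is henselian. The residue field $\rho(\mathcal O)$ is separably closed and transcendental over $\F_p$, so its perfect closure is $\overline K$. As $G$ acts faithfully on $\overline K$, the inertia group is trivial, and $(Fw)^\perf=\overline K{}^G=K^\perf$.
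\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Both conditions are clearly sufficient. Conversely, take $w$ as in Theorem~\ref{thm:main}. If $w$ is nontrivial, then $F^s$ has divisible value group and algebraically closed residue field. Since $F^s/F$ is unramified, (2) holds. If $w$ is trivial, then $K^{p^m}\subset F\subset K^\perf$ for some $m$. As $[K:K^p]=p$, the field $F$ is $K^\perf$ or some $K^{p^j}\simeq K$.
\end{proof}

\begin{Lemma}\label{lem:indep}
If $\alpha_1,\dots,\alpha_J\in\Zhat$ are distinct modulo $\Z$, then the $p^{\alpha_j}$ are linearly independent over $\Z$.
\end{Lemma}

\begin{proof}
Let $m$ run through the factorials, and let $\kappa_j\in[0,m)$ represent $\alpha_j-\alpha_1$ modulo $m$. The gaps between $\kappa_1,\dots,\kappa_J,m$ tend to infinity, since otherwise two of the $\alpha_j$ would differ by an integer. A relation with coefficients $e_j$ gives $p^m-1\mid\sum e_jp^{\kappa_j}$. For large $m$ the sum must be $0$, and then all $e_j$ are $0$.
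\end{proof}

\begin{Lemma}\label{lem:inertia}
There is a $G$-equivariant family of valuations $w_v$ on $F^s$, of residue characteristic $p$, such that the inertia group $J_v$ of $w_v$ in $D_v$ satisfies $J_vP_v=I_v$. The prime-to-$p$ cyclotomic characters of $F$ and $K$ agree.
\end{Lemma}

\begin{proof}
Efrat and Fesenko \cite{EF} show that a field with the absolute Galois group of a local field of characteristic $p$ has a henselian valuation of residue characteristic $p$ whose value group $\Gamma$ satisfies $\Gamma/\ell\Gamma\simeq\Z/\ell$ for all $\ell\ne p$. Apply this to the fixed field of $D_v$ in $F^s$, for one $v$ in each orbit, and transport the valuations by $G$.

The ramification group of $w_v$ is a normal pro-$p$ subgroup of $D_v$, so it lies in $P_v$. Hence the image of $J_v$ in $D_v/P_v\simeq\Zhat'\rtimes\Zhat$ is a normal subgroup isomorphic to $\Zhat'$. It is abelian and $\Zhat$ acts faithfully on $\Zhat'$, so it lies in $I_v/P_v$. If it were a proper subgroup, then $D_v/J_v$ would have an element of prime order $\ell\ne p$. This is impossible in the absolute Galois group of a field of characteristic $p$. Finally, $D_v$ acts on $I_v/P_v$ through each of the two cyclotomic characters, so they agree by Chebotarev's theorem.
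\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Take the $w_v$ from Lemma~\ref{lem:inertia}.

(1) Suppose $F$ has characteristic $0$ and two of the $w_v$ differ on $\overline\Q$. Choose an algebraic number $u$, a unit at all primes above $p$, whose residue is $1$ for the first valuation but not for the second. Its Kummer class over $F(u)$ has order $0$ everywhere, so it is the class of some $\zeta\in\mu$. If $\zeta_v\in\mu$ has the same residue as $u$ at $w_v$, then $\zeta_v$ and $\zeta$ have the same class on an open subgroup of $D_v$. That subgroup fixes only finitely many elements of $\mu$, so $\zeta_v=\zeta$ for all $v$. This contradicts the choice of $u$. Any isomorphism of the common residue field with $k$ is equivariant, because the cyclotomic characters agree.

(2) Decomposition groups of distinct places of $K^s$ meet trivially \cite[Corollary 12.1.3]{NSW}. So an abelian subgroup of $G$ meeting $D_v$ nontrivially lies in $D_v$. Fix $\ell\ne p$. The inertia group of $w_v$ in $G$ has abelian Sylow $\ell$-subgroups, so one of them is a nontrivial subgroup of $D_v$. Suppose $w_{v'}$ is coarser than $w_v$ on $F$. After conjugating $v'$ this holds on $F^s$, and the inertia group of $w_{v'}$ is contained in that of $w_v$. By Sylow's theorem $D_{v'}$ meets a conjugate of $D_v$ nontrivially, so $v$ and $v'$ are conjugate.

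(3) Let $R=k$ in characteristic $p$. In characteristic $0$ let $R\subset\overline\Q$ be the strict henselization of $\Z_{(p)}$ at the valuation in (1). Lift the points of $\PP^1(k)$ to the sections $\mu\cup\{0,\infty\}$ of $\PP^1_R$. Every tame cover of $\PP^1_k$ lifts uniquely to a finite cover of $\PP^1_R$ branched tamely along such sections \cite[Expos\'e XIII, \S2]{SGA1}, compatibly with the action of $\Gal(k/\F_q)$. The fibre of this tower over $f$ is a torsor under $\Gal(\Omega/k(t))$. Choose an $F^s$-point $\tilde f$ of it. The action of $G$ on $\tilde f$ defines $\varphi_f$, and the assertion about $\delta$ follows by considering Kummer covers.

Now reduce $\tilde f$ at $w_v$. If the residue of $f$ lies in $\PP^1(k)$, we obtain a place of $\Omega$ above it that is fixed by $\varphi_f(D_v)$. Otherwise we obtain a geometric generic point, on which $\Gal(\Omega/k(t))$ acts freely. Then $\varphi_f(J_v)=1$, and $\varphi_f(I_v)=\varphi_f(P_v)$ is pro-$p$.
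\end{proof}

\section{The Centres of an Admissible Homomorphism}\label{sec:centres}

From now on $\varphi$ satisfies the hypotheses of Theorem~\ref{thm:hom}. A finite extension of $\F_q$ changes neither the hypotheses nor the centres, and we make such extensions freely. Fix a prime $\ell\ne p$ and an isomorphism $\overline\Q_\ell\simeq\mathbb C$.

\begin{Proposition}\label{prop:open}
For every finite $\Sigma\subset\PP^1(k)$, the image of $G^0$ in the tame fundamental group $\pi_1^t(\PP^1_k\setminus\Sigma)$ is open.
\end{Proposition}

As in the study of neighbourhoods of a Galois section \cite{Tamagawa}, we consider all covers to which $\varphi$ lifts.

\begin{Lemma}\label{lem:many}
If $\varphi$ lifts to $Y$, then all but at most one of the points of $Y(k)$ are centres.
\end{Lemma}

\begin{proof}
Suppose $P\ne P'$ are not centres. Some positive multiple of $P-P'$ is the divisor of a function $h$. By \eqref{eq:eval}, $\varphi^*h$ is constant, so $h$ takes one value at all centres. If $Y=\PP^1$ we can take $h$ of degree $1$, contrary to our hypothesis. So there are infinitely many centres on $\PP^1$, hence on any $Y$, and we again have a contradiction.
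\end{proof}

\begin{Lemma}\label{lem:few}
At most one point of $\PP^1(k)$ is the centre of infinitely many $b\in B(k)$.
\end{Lemma}

\begin{proof}
Fix a prime $\mathfrak p$ of $\overline\Q$ above $p$. The slopes of a sheaf at a closed point are the $\mathfrak p$-adic valuations of its Frobenius eigenvalues, divided by the degree of the point. We first construct a tame sheaf with finite local monodromy and nonconstant slopes.

Take $q$ large and let $\omega$ be the Teichm\"uller character of $\F_q^\times$ at $\mathfrak p$. For distinct $u_1,u_2,u_3\in\F_q^\times$ put
\[
P_t(z)=z^{q-3}(z-u_1)(z-u_2)(z-u_3)(z-t).
\]
Let $\mathcal H$ be the lisse sheaf on $\mathbb A^1\setminus\{0,u_1,u_2,u_3\}$ whose stalk at $t$ is $\HH^1_c$ of the Kummer sheaf $\mathcal L_{\omega(P_t)}$. This is a middle convolution. It is tame, and its local monodromy at $u_i$ and at $0$ is a pseudoreflection with determinant $\omega^2$ and $\omega^{-1}$ respectively \cite[\S3.3]{KatzRLS}. Inverting $z$ and $t$ shows that at $\infty$ it is a finite order twist of a pseudoreflection with determinant $\omega^{-1}$. These determinants are nontrivial, so all local monodromy groups are finite.

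Let $t\in\F_Q$ with $Q=q^m$. Modulo $\mathfrak p$, the trace of Frobenius on $\mathcal H_t$ is $-\sum_{z\in\F_Q}\prod_{j<m}P_t(z)^{q^j}$. The product has degree less than $2(Q-1)$, so this is its coefficient of $z^{Q-1}$. The exponents in $P_t$ differ from $q-1$ by at most $2$. The coefficient is therefore $\Nm_{\F_Q/\F_q}E(t)$, where $E(t)$ is the second elementary symmetric function of $u_1,u_2,u_3,t$. Taking $m$ sufficiently divisible, we see that the multiplicity of the slope $0$ is congruent modulo $p$ to $0$ if $E(t)=0$, and to $1$ otherwise. For general $u_i$, the linear polynomial $E$ has its root outside $\{0,u_1,u_2,u_3\}$. So the slopes of $\mathcal H$ are not constant.

Suppose $a\ne a'$ are both centres of infinitely many points. After a M\"obius transformation, $\mathcal H$ is lisse at $a$ and $a'$ and has different slopes there. Compose the corresponding representation with $\varphi$. Each $I_v$ has finite image, and some open normal subgroup of $G$ has torsion free image. So we obtain a lisse sheaf on a dense open subset of $B$. At a point with centre $a$ or $a'$, its eigenvalues are powers of those of $\mathcal H$ and its slopes are those of $\mathcal H$. By Lafforgue's theorem each irreducible constituent has algebraic eigenvalues up to a constant twist, so all its eigenvalues are algebraic. The slopes of such a sheaf on a curve are the same at all but finitely many points \cite[\S1.3.1 and Theorem 1.3.3(i)]{DK}, a consequence of Abe's crystalline companions. This is a contradiction.
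\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:open}]
Choose $a\notin\Sigma$ that is the centre of a finite number $c$ of points. Suppose the image of $G^0$ lies in an open subgroup of index $d$. After a constant extension, $\varphi$ lifts to the corresponding cover. By Lemma~\ref{lem:many}, at least $d-1$ of the points above $a$ are centres. So $d\le c+1$.
\end{proof}

\section{The Zeros of $L$-functions}\label{sec:zeros}

Until the last paragraph of Section~\ref{sec:units}, we assume that the set $S\subset B(k)$ of points with centre in $\{0,1,\infty\}$ is finite. Let $C=2\operatorname{genus}(B)-2+\#S$ and fix an integer $M>\max(C,1)$. Choose a prime $r\ge8M$, different from $p$, that does not divide the index in Proposition~\ref{prop:open} for $\Sigma=\{0,1,\infty\}$.

Let $y=t^{1/r}$ and assume $\mu_r\subset\F_q$. The preimage of $\Gal(\Omega/\F_q(y))$ in $G$ defines a geometrically connected cover $B'\to B$ of degree $r$, \'etale outside $S$. Let $X\subset B'$ be the preimage of $B\setminus S$. Its Euler characteristic is $-Cr$. We may assume $X(\F_q)\ne\emptyset$. Put
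\[
T=\{0\}\cup\mu_r,\qquad Y=\mathbb A^1\setminus T,\qquad\TT=\mathbb G_m^T,\qquad\iota\colon Y\to\TT,\quad y\mapsto(\tau-y)_{\tau\in T}.
\]
Let $x=(x_\tau)_{\tau\in T}$, where $x_\tau=\varphi^*(\tau-y)$. By \eqref{eq:eval}, $x(b)\in\TT(k)$ is defined for all $b\in X(k)$. For $n\le r$ let $Z_n\subset\TT$ consist of the vectors $(P(\tau))_\tau$ with $P$ monic of degree $n$. This is the set of products of $n$ points of $\iota(Y)$. It is the intersection of $\TT$ with an affine subspace of dimension $n$.

\begin{Proposition}\label{prop:dense}
There is an $\varepsilon>0$ with the following property. For every sufficiently large power $Q$ of $q$ there is an $n$ with $0<n<M$ such that $\Nm x(b)\in Z_n$ for at least $\varepsilon Q^n$ points $b\in X(\F_{Q^n})$. Here $\Nm$ is the norm to $\F_Q$.
\end{Proposition}

All limits in this section are taken as $Q\to\infty$. For a function $u$ on $\TT(\F_Q)$ and a character $\chi=(\chi_\tau)$, put $\hat u(\chi)=\sum_\sigma u(\sigma)\chi(\sigma)$. We use the uniform probability measure on characters, so that $\|\hat u\|^2=\sum|u(\sigma)|^2$. If all $\chi_\tau$ and their product are nontrivial, then $\HH^1(Y_k,\iota^*\mathcal L_\chi)$ has dimension $r$ and is pure of weight $1$. Frobenius divided by $Q^{1/2}$ then gives a conjugacy class $\Theta_\chi$ in the unitary group $\mathrm U_r$. Functions of $\Theta_\chi$ are extended by zero to the other characters. Katz \cite{KatzKR} proved that the $\Theta_\chi$ become equidistributed in $\mathrm U_r$.

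We also use the tannakian theory of convolution on a torus, due to Gabber and Loeser and, over finite fields, to Forey, Fres\'an and Kowalski \cite[Chapters 3 and 4]{FFK}. It attaches to the perverse sheaf $\iota_*\overline\Q_\ell(1/2)[1]$ a reductive subgroup of $\mathrm{GL}_r$, in whose maximal compact subgroup the $\Theta_\chi$ are equidistributed on average over $Q$. By Katz's theorem this group is $\mathrm{GL}_r$, over $\F_q$ and over each finite extension. So each irreducible representation $W$ of $\mathrm{GL}_r$ gives a geometrically simple perverse sheaf $\mathcal P_W$ on $\TT$, pure of weight $0$, with the following properties.
\begin{itemize}
\item The standard representation $V$ gives the original sheaf, and dualizing inverts the support. If $W''\subset W\otimes W'$, then the support of $\mathcal P_{W''}$ lies in the closure of the product of the supports of $\mathcal P_W$ and $\mathcal P_{W'}$.
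\item The trace function $t_W$ of $\mathcal P_W$ satisfies $\hat t_W(\chi)=\Tr(\Theta_\chi|W)$ outside a proportion $o(1)$ of characters.
\end{itemize}
Let $s(W)$ be the dimension of the support, and let $Z_W$ be a smooth dense open subset of the support on which $\mathcal P_W$ is lisse. By the orthogonality relations \cite[\S1.7]{KatzMMP}, the sums of $|t_W|^2$ over $\TT(\F_Q)$ and over $Z_W(\F_Q)$ both tend to $1$. By equidistribution, so does $\|\Tr(\Theta|W)\|$. Hence
\begin{equation}\label{eq:mass}
\|\hat t_W-\Tr(\Theta|W)\|\to0,\qquad\sum_{\sigma\notin Z_W}|t_W(\sigma)|^2\to0,\qquad t_W=O(Q^{-s(W)/2})\text{ on }Z_W.
\end{equation}

Write $W_\lambda$ for the representation of highest weight $\lambda$, and put $|\lambda|=\sum|\lambda_i|$.

\begin{Lemma}\label{lem:small}
If $|\lambda|\le r$, then $s(W_\lambda)=|\lambda|$. If $e\ne0$, then $s(\det^e)\ge r$.
\end{Lemma}

\begin{proof}
Let the positive and negative entries of $\lambda$ form partitions of $a$ and $a'$. Then $W_\lambda\subset V^{\otimes a}\otimes(V^\vee)^{\otimes a'}$, so $s(W_\lambda)\le a+a'$. The character of $W_\lambda$ is the Schur function of the first partition times the conjugate of that of the second, plus terms of bidegree $(a-i,a'-i)$ with $i>0$. Expand it in the $\Tr\Theta^j$ and their conjugates. The coefficient of $(\Tr\Theta)^a(\overline{\Tr\Theta})^{a'}$ is nonzero. Now substitute
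\[
-Q^{-j/2}\sum_{y\in Y(\F_{Q^j})}\chi(\Nm\iota(y))\quad\text{for}\quad\Tr\Theta_\chi^j .
\]
This defines a function $\hat u$ of all characters. It is bounded for $\chi\ne1$ and is $O(Q^{r/2})$ for $\chi=1$. So $\sum|u-t_{W_\lambda}|^2\to0$, by \eqref{eq:mass}.

The function $u$ is supported on vectors $(P(\tau)/P'(\tau))_\tau$ with $P,P'$ monic of degrees $a-i,a'-i$. Such a vector determines $P/P'$, because $a+a'<\#T$. If $i=0$ and $PP'$ is a product of distinct linear factors, only the monomial $(\Tr\Theta)^a(\overline{\Tr\Theta})^{a'}$ contributes. Thus $|u|\gg Q^{-(a+a')/2}$ at $\gg Q^{a+a'}$ points, which forces $s(W_\lambda)\ge a+a'$.

For the second statement we may take $e>0$. Up to sign, $Q^{r/2}\det\Theta_\chi$ is the sum of $\chi$ over $Z_r(\F_Q)$. By Lagrange interpolation $Z_r$ is a hyperplane $\sum c_\tau\sigma_\tau=1$ with $c\in\TT(\F_q)$, so this is a Jacobi sum. With $\gamma$ denoting the Gauss sum divided by $Q^{1/2}$, we get
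\[
\det\Theta_\chi=\pm\chi(c)^{-1}\,\overline{\gamma(\textstyle\prod_\tau\chi_\tau)}\,\prod_\tau\gamma(\chi_\tau).
\]
The $e$-th power of the right side is bounded for all $\chi$. It equals $\pm\hat u$, where $u$ is a translate of
\[
\sigma\mapsto Q^{-(r+2)/2}\sum_{z\in\F_Q^\times}\overline{\mathrm{Kl}_e(z)}\prod_\tau\mathrm{Kl}_e(\sigma_\tau z)
\]
and $\mathrm{Kl}_e$ is the normalized hyper-Kloosterman sum. Deligne's bound $|\mathrm{Kl}_e|\le e$ gives $u=O(Q^{-r/2})$. By \eqref{eq:mass}, the sum of $|u|^2$ over the support of $\mathcal P_{\det^e}$ tends to $1$. So that support has dimension at least $r$.
\end{proof}

\begin{Lemma}\label{lem:support}
Let $0<n<M$, and suppose each scalar $z$ acts on $W=W_\lambda$ by $z^n$. If $s(W)\le n$, then $s(W)=n$ and $Z_W\subset Z_n$.
\end{Lemma}

\begin{proof}
Write $\lambda=(e,\dots,e)+\lambda'$, where $\lambda'$ is a sum of weights of the forms $(1^j,0,\dots,0)$ and $(0,\dots,0,(-1)^j)$ with $j<r/2$. Then $|\lambda'|$ is the sum of these lengths $j$.

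Suppose $|\lambda'|\ge M$. We claim that $\End(W)$ contains some $W_\nu$ with $2M\le|\nu|\le4M$. The triples of weights with nonzero tensor product multiplicity form a semigroup. So it suffices to find $W_\nu$ in $\End(W_\kappa)$, where $\kappa$ is the sum of some of the summands of $\lambda'$. If one summand has length at least $M$, take it for $\kappa$ and let $\nu=(1^M,0,\dots,0,(-1)^M)$. Otherwise choose $\kappa$ with $M\le|\kappa|<2M$, and let $\nu$ be the highest weight of $W_\kappa\otimes W_\kappa^\vee$. This proves the claim. Lemma~\ref{lem:small} now gives $2M\le s(W_\nu)\le2s(W)\le2n$, which is absurd.

So $|\lambda'|<M$. As $\det^e\subset W\otimes W_{\lambda'}^\vee$, we have $s(\det^e)<2M$, and therefore $e=0$. Then $\sum\lambda_i=n\ge s(W)=|\lambda|$. Hence all $\lambda_i\ge0$, $s(W)=n$ and $W\subset V^{\otimes n}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
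Pulling back $\iota^*\mathcal L_\chi$ by $\varphi$ gives a tame rank one sheaf $\mathcal M_\chi$ on $X$, with trace $\chi(\Nm x(b))$ at $b$. By Proposition~\ref{prop:open} it is geometrically trivial for only $O(1)$ characters. Put
\[
\nu_n(\sigma)=Q^{-n/2}\,\#\{b\in X(\F_{Q^n}):\Nm x(b)=\sigma\}.
\]
If $\mathcal M_\chi$ is geometrically nontrivial, then $\HH^1(X_k,\mathcal M_\chi)$ has dimension $Cr$. Let $Q^{1/2}\eta_j$ be its Frobenius eigenvalues of weight $1$. The trace formula gives $\hat\nu_n(\chi)=-\sum_j\eta_j^n+O(Q^{-1/2})$. Using the trivial bound at the other characters, we get $\|\hat\nu_n\|=O(1)$ for $n<M$.

Pullback by $\varphi$ is a Frobenius equivariant map
\[
\HH^1(Y_k,\iota^*\mathcal L_\chi)=\HH^1(\pi_1^t(Y_k),\iota^*\mathcal L_\chi)\to\HH^1(G_{k(B')},\mathcal M_\chi).
\]
It is injective because the image of $G_{k(B')}$ is open. Inertia groups at points of $X$ have pro-$p$ image in $\pi_1^t(Y_k)$, so the map lands in $\HH^1(X_k,\mathcal M_\chi)$. Thus the eigenvalues $\xi_1,\dots,\xi_r$ of $\Theta_\chi$ occur, with their multiplicities, among the $\eta_j$.

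We exploit this through the Fej\'er kernel $\Phi(z)=\sum_{|n|<M}(1-|n|/M)z^n$, in the manner of Montgomery's work on pair correlation \cite{Montgomery}. Since $\Phi\ge0$ on the unit circle,
\[
A(\Theta_\chi):=\sum_{i,i'}\Phi(\xi_{i'}/\xi_i)\le\sum_{i,j}\Phi(\eta_j/\xi_i)\le Cr^2-2\operatorname{Re}\sum_{n=1}^{M-1}\Bigl(1-\frac nM\Bigr)\hat\nu_n(\chi)\overline{\Tr\Theta_\chi^n}+o(1).
\]
On scalar matrices $A=Mr^2$, and $|\Tr|$ attains its maximum on $\mathrm U_r$ exactly at the scalars. As $M>C$, we can fix $h$ with
\[
\int_{\mathrm U_r}(A(\Theta)-Cr^2)\,|\Tr\Theta|^{2h}\,d\Theta>0.
\]
Multiply the inequality by $|\Tr\Theta_\chi|^{2h}$ and average over $\chi$. By equidistribution, for each large $Q$ there is an $n$ for which the inner product of $\hat\nu_n$ with $\Tr(\Theta^n)|\Tr\Theta|^{2h}$ is $\gg1$ in absolute value. The latter function is a fixed finite combination of characters of representations on which $z$ acts by $z^n$. For one such $W$, Parseval's identity and \eqref{eq:mass} give
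\[
1\ll\Bigl|\sum_{\sigma\in Z_W(\F_Q)}\nu_n(\sigma)\overline{t_W(\sigma)}\Bigr|\ll Q^{-(n+s(W))/2}\,\#\{b\in X(\F_{Q^n}):\Nm x(b)\in Z_W\}.
\]
Since $\#X(\F_{Q^n})=O(Q^n)$, we have $s(W)\le n$. Lemma~\ref{lem:support} completes the proof.
\end{proof}

\section{The Equation in Profinite Units}\label{sec:units}

We keep the notation of Section~\ref{sec:zeros}. Let $Q=q^m$, with $m$ running through an infinite set of factorials for which Proposition~\ref{prop:dense} gives the same $n$. Let $\Xi\subset X(\F_{Q^n})$ be the set of $b$ with $\Nm x(b)\in Z_n$. Let $\mathcal R\subset\Zhat'$ be the group of elements having a positive integer multiple in the $\Z$-span of $\{p^\alpha:\alpha\in\Zhat\}$.

\begin{Proposition}\label{prop:sparse}
All orders of all the $x_\tau$ lie in $\mathcal R$.
\end{Proposition}

The proof constructs an auxiliary function, as in Stepanov's method \cite{Bombieri}. It then uses an argument with derivations that is familiar from the theory of $S$-unit equations in characteristic $p$ \cite{DM}. Let $\Fr$ be the $q$-Frobenius of $B'$.

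\begin{Lemma}\label{lem:zero}
Let $D$ be an effective divisor of degree $d$ on $B'$ supported outside $X$, and let $\Psi\in L(D)^{\otimes e}$ be a nonzero function on $X_k^e$. If $0\le\kappa_1<\dots<\kappa_e$ and $q^{\kappa_{i+1}-\kappa_i}>d$ for all $i$, then $b\mapsto\Psi(\Fr^{\kappa_1}b,\dots,\Fr^{\kappa_e}b)$ has at most $edq^{\kappa_e}$ zeros on $X$.
\end{Lemma}

\begin{proof}
Choose a basis of $L(D)$ with distinct orders of vanishing, all at most $d$, at a point of $X(\F_q)$. The resulting basis of $L(D)^{\otimes e}$ pulls back to functions whose orders $\sum o_iq^{\kappa_i}$ at that point are distinct. So the pullback of $\Psi$ is nonzero. It has at most $d\sum q^{\kappa_i}$ poles.
\end{proof}

\begin{Lemma}\label{lem:Sunit}
Let $z_1,\dots,z_e\in k(B')^\times$ have sum $0$, and suppose each has at most $a$ distinct zeros and poles. Then for some $i\ne j$ the divisor of $z_i/z_j$ is a sum of at most $H$ terms $\pm p^\kappa(b)$ with $\kappa\ge0$. Here $H$ depends only on $e$, $a$ and $B'$.
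\end{Lemma}

\begin{proof}
We use induction on $e$, the case $e=2$ being trivial. Doubling $a$, we may assume $z_e=1$, and we may assume that $z_1$ is not constant. Write $z_i=f_i^{p^\kappa}$ with $\kappa$ maximal, and fix a nonzero differential $\omega$ on $B'$. Differentiating $\sum f_i=0$ gives $\sum_{i<e}c_if_i=0$, where the $c_i=df_i/(f_i\omega)$ are not all zero. As $df_i/f_i$ has simple poles, the nonzero $c_i$ have bounded degree. By induction the divisor of some $c_if_i/(c_jf_j)$ has the required form. Hence so do those of $f_i/f_j$ and $z_i/z_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
Let $u_1,\dots,u_s$ be a basis of $\mathcal O(X)^\times$ modulo constants. Each $x_\tau$ is a constant times a monomial in the $u_j$ with exponents in $\Zhat'$. Fix $I\subset\mu_r$ with $n+1$ elements. Choose a power $A$ of $p$ with $n\sum\deg u_j<A\min(\varepsilon,1)$, and then an integer $L$ with $L^{n+1}>A^s((n+1)L)^n$.

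For each integer vector $i\in[0,L)^I$ put $x^i=\prod_{\tau\in I}x_\tau^{i_\tau}$. Let $e(i)\in[0,Q-1)^s$ be its vector of exponents reduced modulo $Q-1$. On $X(\F_{Q^n})$, the functions $\Nm x^i(b)$ and $\Nm u^{e(i)}(b)$ differ by a constant factor. Since $Z_n$ lies in an affine space of dimension $n$, their restrictions to $\Xi$ span a space of dimension at most $((n+1)L)^n$.

More than this many indices $i$ have $e(i)$ congruent modulo $A$ to the same $e_0\in[0,A)^s$. For these indices write $u^{e(i)}=u^{e_0}h_i^A$. Dividing by $\Nm u^{e_0}$ and taking $A$-th roots preserves linear dependence. So there are $c_i\in k$, not all zero, such that
\[
\Psi(b_1,\dots,b_n)=\sum_ic_i\,h_i(b_1)\cdots h_i(b_n)
\]
vanishes at $(b,\Fr^mb,\dots,\Fr^{(n-1)m}b)$ for all $b\in\Xi$. The $h_i$ lie in some $L(D)$ with $\deg D\le(Q/A)\sum\deg u_j$. Lemma~\ref{lem:zero} and the choice of $A$ give $\Psi=0$. Specializing $b_2,\dots,b_n$ shows that the $h_i$ are linearly dependent.

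By Lemma~\ref{lem:Sunit} there are $i\ne i'$ such that every order of $x^{i-i'}$ is congruent modulo $Q-1$ to a sum of at most $H$ terms $\pm p^\kappa$. Here $H$ is independent of $Q$. The same $j=i-i'$ occurs for infinitely many $Q$. The sums of at most $H$ terms $\pm p^\alpha$ form a compact set, and $Q-1\to0$ in $\Zhat'$. So all orders of $x^j$ lie in $\mathcal R$.

Choose $\zeta\in I$ with $j_\zeta\ne0$. We have $1-t=\prod_{\tau\in\mu_r}(\tau-y)$. By \eqref{eq:eval}, at a point of $B'$ with centre $\zeta$ the order of $x^j$ is $j_\zeta$ times that of $\varphi^*(1-t)$. Every point of $B$ with centre $1$ lies below such a point, because $\varphi(G^0)$ permutes the conjugates of $y$ transitively. Thus $\ord_b\varphi^*(1-t)\in\mathcal R$ for all $b\in B(k)$ with centre $1$.

This last statement concerns only $\varphi$ and $t$, so it also holds with $1-t$ or $t/(t-1)$ in place of $t$. This gives the corresponding statements for $\varphi^*t$ at centre $0$ and for $\varphi^*(1-t)$ at centre $\infty$. By \eqref{eq:eval}, $r$ times any nonzero order of an $x_\tau$ is an integer multiple of one of these orders.
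\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
The divisors of the $u_j$ are linearly independent, so by Proposition~\ref{prop:sparse} the exponents of the $x_\tau$ lie in $\mathcal R$. Hence for some integer $d\ge1$,
\[
x^d=g_1^{q^{\beta_1}}\cdots g_J^{q^{\beta_J}},
\]
where the $g_j\colon X\to\TT$ are nonconstant morphisms over $\F_q$ and the $\beta_j\in\Zhat$ are distinct modulo $\Z$. By Lemma~\ref{lem:many} and \eqref{eq:eval}, $x$ takes infinitely many values, so $J\ge1$. We show that $J=1$.

Let $Z$ be the image of $Z_n$ under the $d$-th power map, and let $\kappa_j\in[0,m)$ represent $\beta_j-\beta_1$ modulo $m$. Since $Z$ is defined over $\F_q$, every $b\in\Xi$ satisfies
\[
\prod_{j=1}^J\prod_{i=0}^{n-1}g_j(\Fr^{\kappa_j+im}b)=(\Nm x(b)^d)^{q^{-\beta_1}}\in Z.
\]
As in Lemma~\ref{lem:indep}, the gaps between the numbers $\kappa_j+im$ and $nm$ tend to infinity. Let $R$ be a Laurent polynomial vanishing on $Z$, and consider the function $\Psi=R(\prod_{j,i}g_j(b_{ji}))$ on $X^{Jn}$. If $\Psi\ne0$, then Lemma~\ref{lem:zero} gives $\#\Xi=o(Q^n)$, which is false. So $Z$ contains the product of the curves $g_j(X)$, each taken $n$ times.

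The variety $Z_n$ contains no translate of a one parameter subgroup. Indeed, decompose such a translate into its weight components. Each is the vector of values of a nonzero polynomial of degree at most $n$, and their supports are disjoint. Since $\#T>2n$ there is only one component, and its weight is $0$ because the polynomials defining $Z_n$ are monic. So $Z$ contains no coset of positive dimension either. Multiplying an irreducible variety by a curve raises its dimension unless its stabilizer is infinite. Therefore $Jn\le\dim Z=n$, and $J=1$.

We now have $x^d=g_1^{q^\beta}$. As $q$ is a unit in $\Zhat'$, we may change $g_1$ and $\beta$ so that $p\nmid d$. If $b$ has centre $y_b\in Y(k)$, then $x(b)=\iota(y_b)$, and infinitely many $y_b$ occur. So $g_1$ maps $X$ into the curve $\{\iota(y)^d\}$.

Suppose $c\in\TT(k)$ and $\iota(y')=c\,\iota(y)$ for infinitely many pairs $(y,y')$. Subtracting two coordinates shows that $c=1$. Hence the separable map $y\mapsto\iota(y)^d$ is birational onto its image, and $g_1=\iota(\eta)^d$ for a nonconstant $\eta\in\F_q(B')$. The quotient $x/\iota(\eta)^{q^\beta}$ is torsion, hence constant. By the same observation it is $1$. With $g=\eta^r$ we obtain
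\[
\varphi^*t=g^{q^\beta},\qquad\varphi^*(1-t)=(1-g)^{q^\beta}.
\]
These identities hold over a finite extension $K'$ of the original field $K$. The first shows that $g$ is Galois invariant, so $g\in K$. They then hold over $K$, since $\widehat K\to\widehat{K'}$ is injective.

It remains to remove the assumption that $S$ is finite. By Lemma~\ref{lem:few} it holds for some M\"obius transform $t'$ of $t$, so $\varphi^*t'=g'^{p^{\alpha'}}$ with $g'$ nonconstant. By \eqref{eq:eval}, every point of $\PP^1(k)$ is then the centre of only finitely many points. So the assumption holds for $t$ as well.
\end{proof}

\begin{thebibliography}{SGA1}

\bibitem[Bom]{Bombieri} E. Bombieri, \emph{Counting points on curves over finite fields (d'apr\`es S. A. Stepanov)}, S\'eminaire Bourbaki, Exp. 430 (1973).

\bibitem[DM]{DM} H. Derksen and D. Masser, \emph{Linear equations over multiplicative groups, recurrences, and mixing I}, Proc. London Math. Soc. \textbf{104} (2012).

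\bibitem[Dit]{Dittmann} P. Dittmann, \emph{Characterising local fields of positive characteristic by Galois theory and the Brauer group}, arXiv:2309.05398.

\bibitem[DK]{DK} V. Drinfeld and K. S. Kedlaya, \emph{Slopes of indecomposable $F$-isocrystals}, Pure Appl. Math. Q. \textbf{13} (2017), arXiv:1604.00660.

\bibitem[Efr]{Efrat} I. Efrat, \emph{Recovering higher global and local fields from Galois groups: an algebraic approach}, Geom. Topol. Monogr. \textbf{3} (2000), 273--279.

\bibitem[EF]{EF} I. Efrat and I. Fesenko, \emph{Fields Galois-equivalent to a local field of positive characteristic}, Math. Res. Lett. \textbf{6} (1999).

\bibitem[EP]{EP} A. J. Engler and A. Prestel, \emph{Valued fields}, Springer, 2005.

\bibitem[FFK]{FFK} A. Forey, J. Fres\'an and E. Kowalski, \emph{Arithmetic Fourier transforms over finite fields: generic vanishing, convolution, and equidistribution}, arXiv:2109.11961.

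\bibitem[GKS]{GKS} L. Gitin, J. Koenigsmann and B. Stock, \emph{The Galois characterisation of $p$-adically closed fields: a modern perspective}, arXiv:2602.08095.

\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Ka96]{KatzRLS} N. M. Katz, \emph{Rigid local systems}, Ann. of Math. Stud. 139, 1996.

\bibitem[Ka05]{KatzMMP} N. M. Katz, \emph{Moments, monodromy, and perversity}, Ann. of Math. Stud. 159, 2005.

\bibitem[Ka13]{KatzKR} N. M. Katz, \emph{On a question of Keating and Rudnick about primitive Dirichlet characters with squarefree conductor}, Int. Math. Res. Not. (2013).

\bibitem[Koe]{Koenigsmann} J. Koenigsmann, \emph{Decidability in local and global fields}, Proceedings of the ICM, Rio de Janeiro, 2018.

\bibitem[Mon]{Montgomery} H. L. Montgomery, \emph{The pair correlation of zeros of the zeta function}, Proc. Sympos. Pure Math. \textbf{24} (1973).

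\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[ST]{ST} M. Sa\"idi and A. Tamagawa, \emph{On the Hom-form of Grothendieck's birational anabelian conjecture in characteristic $p>0$}, Algebra Number Theory \textbf{5} (2011), arXiv:0912.1972.

\bibitem[Tam]{Tamagawa} A. Tamagawa, \emph{The Grothendieck conjecture for affine curves}, Compositio Math. \textbf{109} (1997).

\bibitem[Uch]{Uchida} K. Uchida, \emph{Isomorphisms of Galois groups of algebraic function fields}, Ann. of Math. \textbf{106} (1977).

\end{thebibliography}

\end{document}
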